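\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\len}{\operatorname{length}}

\begin{document}

\title{An exponential bound for simultaneous Wieferich primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $a_1,\ldots,a_s$ be multiplicatively independent positive rational numbers of height at most $H$. We show unconditionally that the primes $p$ with $a_i^{p-1}\equiv 1 \pmod{p^2}$ for all $i$ have upper density $O\big((\log H)^3e^{-s/(400\log H)}\big)$. Hence all but $O(\log H\log\log H)$ prime bases up to $H$ have infinitely many non-Wieferich primes. We also prove an almost exponential tail bound for the least non-Wieferich base of $p$, and show that this base is at most $(\log p)^{1+\varepsilon}$ outside a power-saving set of primes.
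\end{abstract}

\section{Introduction}

A prime $p$ is \emph{Wieferich} to the base $a\in\Q_{>0}$ if $a$ is a $p$-adic unit and $a^{p-1}\equiv 1\pmod{p^2}$. It is an old problem to show that every base $a\neq 1$ has infinitely many non-Wieferich primes. We prove that the possible counterexamples of height at most $H$ generate a group of rank $O(\log H\log\log H)$. Here the height of a fraction in lowest terms is the larger of its numerator and denominator. The rank bound follows from our main result:

\begin{theorem}\label{thm_main}
Let $H\geq 2$, and let $a_1,\ldots,a_s$ be multiplicatively independent positive rational numbers of height at most $H$. Let $\mathcal W$ be the set of primes that are Wieferich to all of $a_1,\ldots,a_s$. For every $X\geq H^{3s}$ we have
\[
\sum_{p\in\mathcal W,\ p\leq X}\log p\ \ll\ (\log H)^3\exp\left(-\frac{s}{400\log H}\right)X,
\]
with an absolute implied constant.
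\end{theorem}

Call a base \emph{exceptional} if its Wieferich primes have density $1$. A base with only finitely many non-Wieferich primes is exceptional.

\begin{corollary}\label{cor_rank}
For $H\geq 3$, the exceptional bases of height at most $H$ generate a group of rank $O(\log H\log\log H)$. In particular, for all but $O(\log H\log\log H)$ primes $\ell\leq H$, the non-Wieferich primes to the base $\ell$ have positive upper density.
\end{corollary}

We can also count all integer bases, and replace density $1$ by any positive density.

\begin{theorem}\label{thm_count}
Let $H\geq 3$ and $0<\delta\leq 1$. The number of positive integers $a\leq H$ whose Wieferich primes have lower density at least $\delta$ is at most
\[
\exp\left(O\left(\sqrt{\log H\log\log H}+(\log H)^{2/3}(\log 1/\delta)^{1/3}\right)\right).
\]
\end{theorem}

Our last application concerns the least positive integer $\ell_p$ with $\ell_p^{\,p-1}\not\equiv 1\pmod{p^2}$.

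\begin{theorem}\label{thm_least}
\begin{enumerate}
\item There is an absolute constant $c>0$ such that, for $2\leq Y\leq\log X$,
\[
\#\{p\leq X \mid \ell_p>Y\}\ll \pi(X)\exp\left(-cY/(\log Y)^2\right).
\]
\item For every integer $k\geq 1$ we have $\sum_{p\leq X}\ell_p^{\,k}\ll_k\pi(X)$.
\item For every $\varepsilon>0$ there is a $\gamma>0$ such that $\ell_p\leq(\log p)^{1+\varepsilon}$ for all but $O_\varepsilon(X^{1-\gamma})$ primes $p\leq X$.
\end{enumerate}
\end{theorem}

\begin{remark}
Part 1 determines the size of $\ell_p$ for almost all primes: if $\omega(p)\to\infty$, however slowly, then $\ell_p\leq\omega(p)$ on a set of density $1$. On the other hand, we do not solve the problem for every base. Our results bound the number of exceptional bases, but do not decide whether a given base is one of them.
\end{remark}

Silverman \cite{Silverman} deduced the infinitude of non-Wieferich primes to every base from the $abc$ conjecture. Unconditional results are very recent. Following Matsusaka's nonvanishing theorem for finite zeta values \cite{Matsusaka}, Bachmann \cite{Bachmann} settled the base $2$. A proportion greater than one third for that base is obtained in \cite{OneThird}, and Nishibuchi \cite{Nishibuchi} treats the Fibonacci analogue. These theorems concern particular bases, and we do not use them. As for $\ell_p$, Lenstra \cite{Lenstra} proved that $\ell_p\ll(\log p)^2$ for all $p$. Bourgain, Ford, Konyagin and Shparlinski \cite{BFKS} lowered the exponent to $463/252+o(1)$, and proved part 3 of theorem \ref{thm_least} with $5/3+\varepsilon$ in place of $1+\varepsilon$. Shteinikov \cite{Shteinikov} obtained $3/2+\varepsilon$ for almost all primes.

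Here is an outline of the argument. Products of the $a_i$ are so numerous that, after clearing denominators, they give many solutions of a single equation $x_1+\cdots+x_n=v$ with $n$ about $\log H$. To this equation we attach the integral polynomial
\begin{equation}\label{eq_w}
w_p(x)=\frac{x_1^p+\cdots+x_n^p-v-(x_1+\cdots+x_n-v)^p}{p}.
\end{equation}
Modulo $p$ and to order less than $p$, its expansion at a solution $b$ is $w_p(b)+\sum_i b_i\log(x_i/b_i)$. Only the constant term depends on $p$, and for $p\in\mathcal W$ this term is the same at all our solutions. We then form a rational matrix from the Taylor coefficients of monomials in $x$, $b$ and $\sum_i b_i\log(x_i/b_i)$. It has full rank over $\Q$, but small rank modulo each $p\in\mathcal W$ in a long range. A nonzero minor is therefore divisible by a high power of each such prime, and its size bounds their number.

Section \ref{sect_prelim} collects three lemmas from commutative algebra. Section \ref{sect_zero} proves the zero estimate that gives full rank. It needs no assumption on the position of the solutions other than their positivity, which is why solutions found by the pigeonhole principle suffice. In section \ref{sect_matrix} we carry out the determinant argument, with explicit dependence on $n$, and in section \ref{sect_conclusion} we deduce the theorems above.

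Several of the ingredients are classical. The polynomial \eqref{eq_w} is a form of the Witt addition polynomial, and its interpretation as an entropy modulo $p$ is due to Kontsevich \cite{Kontsevich} and Leinster \cite{Leinster}. Polynomials in $x$, $x^p$ and a truncated logarithm were used, for one prime and one variable, in Heath-Brown's version of Stepanov's method \cite{HeathBrown}. Our determinant is an interpolation determinant in the sense of Laurent \cite{Laurent}. The zero estimate follows the pattern of \cite{Philippon,Wustholz} and of Faltings' product theorem \cite{Faltings}, and it ends with an argument on logarithmic differentials as in Ax \cite{Ax}.

\medskip

\noindent\textbf{Notation.} Implied constants are absolute unless a subscript says otherwise. We use the following conventions:
\begin{itemize}
\item $q_p(a)=(a^{p-1}-1)/p \bmod p$ is the Fermat quotient of a $p$-adic unit $a$. It satisfies $q_p(ab)=q_p(a)+q_p(b)$.
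\item $\theta(\mathcal P;X)=\sum_{p\in\mathcal P,\,p\leq X}\log p$ for a set of primes $\mathcal P$. By the prime number theorem, the lower and upper densities of $\mathcal P$ among the primes are the lower and upper limits of $\theta(\mathcal P;X)/X$. Chebyshev's functions satisfy $\theta(X)\leq\psi(X)\leq 2X$.
\item Products, exponentials and logarithms of $n$-tuples are taken coordinatewise, $\langle b,t\rangle=\sum_i b_it_i$, and $|\kappa|$ is the sum of the entries of a multi-index $\kappa$.
\end{itemize}

\section{Preliminaries on Hilbert functions and degrees}\label{sect_prelim}

For a finite set $S\subset\Z^n$, let $h_S(L)$ be the dimension of the space of functions $S\to\Q$ given by polynomials of total degree at most $L$. Clearly $h_S(L)\leq(L+1)^n$.

\begin{lemma}\label{lemma_doubling}
We have $h_S(2L)\leq 2^nh_S(L)$.
\end{lemma}

\begin{proof}
Fix a monomial order that refines the total degree. Call a monomial standard if it is not the leading monomial of a polynomial vanishing on $S$. Then $h_S(k)$ is the number of standard monomials of degree at most $k$, and every divisor of a standard monomial is standard. Halving all exponents and rounding down therefore sends standard monomials of degree at most $2L$ to standard monomials of degree at most $L$. The fibres of this map have at most $2^n$ elements.
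\end{proof}

\begin{lemma}\label{lemma_robust}
Let $B,L$ be positive integers and let $S_0\subset\Z^n$ be a finite set with more than $B(L+1)^n$ elements. There is a nonempty $S\subseteq S_0$ such that every polynomial over $\Q$ of degree at most $L$ which vanishes at all but at most $B$ points of $S$ vanishes on all of $S$.
\end{lemma}

\begin{proof}
Start with $S=S_0$. If some polynomial violates the conclusion, delete from $S$ the points where it is nonzero. This removes at most $B$ points and strictly decreases $h_S(L)$. The process thus stops after at most $(L+1)^n$ steps, and some points remain.
\end{proof}

Now consider $\C^{2n+1}$ with coordinates $x=(x_1,\ldots,x_n)$, $y=(y_1,\ldots,y_n)$ and $z$, and fix positive integers $D,M$.

\begin{definition}
A polynomial is of type $(D,M)$ if it has total degree at most $D$ in $x$ and total degree at most $M$ in $(y,z)$. For an irreducible subvariety $Z\subseteq\C^{2n+1}$, we write $\deg Z$ for the degree of its closure in $\mathbb P^n\times\mathbb P^{n+1}$ with respect to $\mathcal O(D,M)$. We write $Z_x,Z_y\subseteq\C^n$ for the closures of its projections to the $x$- and $y$-coordinates.
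\end{definition}

Expand $\deg Z$ in terms of the two hyperplane classes. All terms are non-negative, and the one containing the first class to the power $\dim Z_x$ is nonzero. Hence
\begin{equation}\label{eq_deg}
\deg Z\geq D^{\dim Z_x}.
\end{equation}
We need the following form of B\'ezout's inequality (cf.~\cite[Proposition 3.3]{Philippon}), whose proof we recall.

\begin{lemma}\label{lemma_bezout}
Let $I\neq 0$ be an ideal of $\C[x,y,z]$ generated by polynomials of type $(D,M)$. Then
\[
\sum_Z\len(\mathcal O_Z/I\mathcal O_Z)\deg Z\leq 4^nD^nM^{n+1},
\]
where $Z$ runs over the irreducible components of the zero set $V(I)$, and $\mathcal O_Z$ is the local ring of $\C^{2n+1}$ along $Z$.
\end{lemma}

\begin{proof}
Put $\Gamma_0=\C^{2n+1}$, which has degree $\binom{2n+1}{n}D^nM^{n+1}\leq4^nD^nM^{n+1}$. Suppose given an effective cycle $\Gamma_{k-1}$ of codimension $k-1$ with no component inside $V(I)$. Choose a linear combination $g_k$ of the generators that vanishes identically on no component of $\Gamma_{k-1}$. Write $\Gamma_{k-1}\cdot\operatorname{div}(g_k)=\Gamma_k+\Gamma_k'$, where $\Gamma'_k$ collects the components contained in $V(I)$. Then $\deg\Gamma_k+\deg\Gamma'_k\leq\deg\Gamma_{k-1}$, so $\sum_k\deg\Gamma'_k\leq\deg\Gamma_0$.

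Let $Z$ be a component of $V(I)$ of codimension $k$. No component of $\Gamma'_i$ with $i<k$ contains $Z$. Hence $g_1,\ldots,g_k$ is a system of parameters, and so a regular sequence, in the regular local ring $\mathcal O_Z$. The multiplicity of $Z$ in $\Gamma'_k$ is then the length of $\mathcal O_Z/(g_1,\ldots,g_k)$, which is at least that of $\mathcal O_Z/I\mathcal O_Z$.
\end{proof}

\section{A zero estimate at positive points}\label{sect_zero}

The important feature of the next bound is that it does not depend on $D$.

\begin{proposition}\label{prop_zero}
Let $F\in\C[x,y,z]$ be of type $(D,M)$, where $D>4^nM^{n+1}$. Let $\Sigma$ be the set of $b\in\mathbb R_{>0}^n$ such that
\begin{itemize}
\item the polynomial $F(x,b,z)\in\C[x,z]$ is nonzero, and
\item the function $t\mapsto F(be^t,b,\langle b,t\rangle)$ vanishes at $t=0\in\C^n$ to order greater than $(2n+1)nD$.
\end{itemize}
Then $\#\Sigma\leq(2n+1)4^nM^{n+1}$.
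\end{proposition}

We shall attach to each $b\in\Sigma$ a component of a locus where many derivatives of $F$ vanish. B\'ezout's inequality shows that there are few such components, and that they are as tangent to the directions of differentiation as they can be. This tangency then forces different points $b$ to have different components.

\begin{proof}
We may assume $F\neq0$. The derivations
\[
\partial_i=x_i\frac{\partial}{\partial x_i}+y_i\frac{\partial}{\partial z}\qquad(1\leq i\leq n)
\]
commute and preserve the polynomials of type $(D,M)$. Moreover $\partial^\kappa F$ is the derivative of order $\kappa$ of $F(xe^t,y,z+\langle y,t\rangle)$ at $t=0$. For $0\leq j\leq 2n+1$, let $I_j$ be the ideal generated by the $\partial^\kappa F$ with $|\kappa|\leq jnD$, and put $V_j=V(I_j)$.

Let $b\in\Sigma$. The point $\xi_b=(b,b,0)$ lies on $V_{2n+1}\subseteq\cdots\subseteq V_0$. The dimensions of these $2n+2$ sets at $\xi_b$ lie between $0$ and $2n$, so two consecutive ones agree. Thus for some $j\leq 2n$ there is an irreducible component $Z$ of $V_j$ with
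\[
\xi_b\in Z\subseteq V_{j+1}.
\]
It suffices to show that for each $j$ at most $4^nM^{n+1}$ components arise in this way, and that each arises from only one $b$.

\medskip

\noindent\emph{Step 1: the multiplicity of $Z$.} Let $\mathfrak m$ be the maximal ideal of $\mathcal O=\mathcal O_Z$ and let $K=\mathcal O/\mathfrak m$ be the function field of $Z$. Let $\Theta$ be the kernel of the $K$-linear map
\[
K^n\to\operatorname{Hom}_K(\mathfrak m/\mathfrak m^2,K),\qquad \mu\mapsto\Big(g\mapsto\sum_i\mu_i\cdot(\partial_ig\bmod\mathfrak m)\Big),
\]
and set $e=\dim_K\Theta$ and $r=n-e$. After renumbering, we can find $g_1,\ldots,g_r\in\mathfrak m$ such that $(\partial_ig_k)_{i,k\leq r}$ is the identity matrix modulo $\mathfrak m$. Consider the ideals
\[
J_k=\{G\in\mathcal O\mid\partial^\kappa G\in\mathfrak m\text{ for all }\kappa\in\Z_{\geq0}^r\text{ with }|\kappa|<k\}.
\]
By Leibniz's rule, the map $G\mapsto(\partial^\kappa G\bmod\mathfrak m)_{|\kappa|=k}$ is $\mathcal O$-linear on $J_k$, and its kernel is $J_{k+1}$. It is surjective, because it sends $g^\kappa$ to $\kappa!$ times the basis vector of index $\kappa$. Since $Z\subseteq V_{j+1}$, we have $I_j\mathcal O\subseteq J_{nD+1}$. Therefore
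\begin{equation}\label{eq_length}
\len(\mathcal O/I_j\mathcal O)\geq\binom{nD+r}{r}\geq D^{n-e}.
\end{equation}

\medskip

\noindent\emph{Step 2: counting components.} We now write $x_i,y_i,z$ also for the images of the coordinates in $K$. Each $\mu\in\Theta$ induces a derivation $\partial_\mu$ of $K$, with
\begin{equation}\label{eq_derivations}
\partial_\mu x_i=\mu_ix_i,\qquad\partial_\mu y_i=0,\qquad\partial_\mu z=\sum_i\mu_iy_i.
\end{equation}
No $x_i$ is zero in $K$, since $\xi_b\in Z$. So $\mu$ is determined by the restriction of $\partial_\mu$ to the subfield $\C(x,y)$ of $K$, and
\begin{equation}\label{eq_trdeg}
e\leq\operatorname{trdeg}_{\C(y)}\C(x,y)\leq\dim Z_x.
\end{equation}
By \eqref{eq_deg} and \eqref{eq_length}, the term of $Z$ in lemma \ref{lemma_bezout}, applied to $I_j$, is at least $D^{\,n-e+\dim Z_x}\geq D^n$. Hence at most $4^nM^{n+1}$ components arise for each $j$. Since $D>4^nM^{n+1}$, we also get $e=\dim Z_x$. Both inequalities in \eqref{eq_trdeg} are thus equalities, and the projection of $Z$ to $Z_x\times Z_y$ is dominant.

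\medskip

\noindent\emph{Step 3: $z$ is algebraic over $\C(x,y)$.} Otherwise $Z=Z_x\times Z_y\times\C$, so $(b,b,\zeta)\in Z\subseteq V_1$ for every $\zeta\in\C$. This means that $F(be^t,b,\zeta+\langle b,t\rangle)$ vanishes at $t=0$ to order greater than $nD$ for every $\zeta$. The same then holds for its leading coefficient as a polynomial in $\zeta$. That coefficient is $G(be^t)$, where $G(x)\neq0$ is the leading coefficient of $F(x,b,z)$ in $z$. This is impossible, because $G$ has degree at most $D$.

\medskip

\noindent\emph{Step 4: $Z$ determines $b$.} By steps 2 and 3, the field $K$ has transcendence degree $e$ over $\C(y)$, so the $\partial_\mu$ are all the derivations of $K$ over $\C(y)$. Then \eqref{eq_derivations} says that
\[
dz=\sum_iy_i\frac{dx_i}{x_i}\qquad\text{in }\Omega_{K/\C(y)}.
\]
Suppose that $z$ is transcendental over $\C(y)$. Extend it to a transcendence basis $z,z_2,\ldots,z_e$, and view $K$ as a function field in one variable over $\C(y,z_2,\ldots,z_e)$. At a pole of $z$ the left side has a pole of order at least $2$, while the right side has at most a simple pole. This contradiction shows that $z$ is algebraic over $\C(y)$, so both sides are zero.

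Any $\C$-derivation $\partial$ of $\C(Z_x)$ extends to a derivation of $K$ that kills $y$. Hence $\sum_iy_i\,\partial x_i/x_i=0$ in the subring $\C(Z_x)\otimes_\C\C[Z_y]$ of $K$, and we may specialize $y$ to any point $\beta\in Z_y$. It follows that $\sum_i\beta_i\,dx_i/x_i$ vanishes on the smooth locus of $Z_x\cap(\C^\times)^n$. This locus is connected and dense for the complex topology. If $\beta$ is real, the function $\sum_i\beta_i\log|x_i|$ is therefore constant on $Z_x\cap(\C^\times)^n$.

Suppose now that $b'\in\Sigma$ also satisfies $\xi_{b'}\in Z$. Then $b$ and $b'$ both lie in $Z_x\cap Z_y$. Taking $\beta=b$ and $\beta=b'$ and subtracting, we find
\[
\sum_i(b_i-b'_i)(\log b_i-\log b'_i)=0.
\]
Since the logarithm is strictly increasing, $b=b'$.
\end{proof}

\section{Fermat quotients on a hyperplane}\label{sect_matrix}

\subsection{Notation and the interpolation matrix}

Fix integers $v\geq n\geq2$, and let $\Pi(n,v)$ be the set of $b\in\Z_{>0}^n$ with $b_1+\cdots+b_n=v$. The polynomial $w_p$ of \eqref{eq_w} has integer coefficients and degree at most $p$. For $b\in\Pi(n,v)$ we have $w_p(b)=\sum_i(b_i^p-b_i)/p$. In particular,
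\begin{equation}\label{eq_entropy}
w_p(b)\equiv\sum_ib_iq_p(b_i)\pmod p\qquad\text{if }p\nmid b_1\cdots b_n.
\end{equation}
Fix also an arbitrary integer $c_p$ for each prime $p$, and put
\[
\mathcal P_b=\{p\mid w_p(b)\equiv c_p \pmod p\}.
\]
Our aim is to show that $\mathcal P_b$ is sparse up to a given $X$ for all but a few $b$.

Let $S\subseteq\Pi(n,v)$ be nonempty, and let $D,L,T$ be positive integers with $2L\leq D\leq T$. Choose a set $\mathcal M$ of $h_S(L)$ monomials in $y$, of degree at most $L$, that are linearly independent as functions on $S$. For $b\in S$ set
\[
\lambda_b(u)=\sum_ib_i\log(1+u_i)\in\Q[[u_1,\ldots,u_n]].
\]

\begin{definition}
The matrix $\Phi$ has rows indexed by the pairs $(b,\kappa)\in S\times\Z_{\geq0}^n$ with $|\kappa|\leq T$, and columns indexed by the triples $(m,f,l)\in\Z_{\geq0}^n\times\mathcal M\times\Z$ with $|m|\leq D$ and $0\leq l<L$. The corresponding entry is the coefficient of $u^\kappa$ in
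\[
\big(b(1+u)\big)^m\,f(b)\,\lambda_b(u)^l.
\]
\end{definition}

\begin{lemma}\label{lemma_size}
The entries of $\Phi$ have absolute value at most $2^T(2v)^{2D}$. They have a common denominator $d$, with no prime factor greater than $T$, such that $\log d\leq2T(1+\log L)$.
\end{lemma}

\begin{proof}
On the polydisc $|u_i|\leq1/2$ we have $|b_i(1+u_i)|\leq2v$ and $|\lambda_b(u)|\leq v$. Also $|f(b)|\leq v^L$. The first claim follows from Cauchy's inequality and $2L\leq D$.

Each entry is an integral combination of fractions $1/(j_1\cdots j_l)$ with $j_1\geq\cdots\geq j_l\geq1$ and $j_1+\cdots+j_l\leq T$. As $j_i\leq T/i$, we can take $d=\prod_{i=1}^L\operatorname{lcm}(1,\ldots,\lfloor T/i\rfloor)$. Then $\log d=\sum_{i\leq L}\psi(T/i)\leq2T(1+\log L)$.
\end{proof}

The arithmetic input is contained in the next lemma.

\begin{lemma}\label{lemma_rank}
Let $p>T$ be a prime. The rows $(b,\kappa)$ of $\Phi$ with $p\in\mathcal P_b$ have rank at most $(2p)^nh_S(L)$ modulo $p$.
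\end{lemma}

\begin{proof}
We work in $\F_p[u]/(u_1,\ldots,u_n)^{T+1}$, and substitute $x=b(1+u)$. The term $(\sum_ix_i-v)^p=\langle b,u\rangle^p$ of \eqref{eq_w} is homogeneous of degree $p$ in $u$. So the part of the integral polynomial $w_p(b(1+u))$ of degree less than $p$ is
\[
w_p(b)+\sum_ib_i^p\sum_{j=1}^{p-1}\frac1p\binom pju_i^j.
\]
Since $\frac1p\binom pj\equiv(-1)^{j-1}/j\pmod p$, we obtain $\lambda_b(u)=w_p(b(1+u))-c_p$ in our ring whenever $p\in\mathcal P_b$.

On the rows in question, the column $(m,f,l)$ therefore consists of the coefficients of $f(b)G(b(1+u))$, where $G=x^m(w_p-c_p)^l$ does not depend on $b$. The degree of $G$ is at most $D+p(L-1)\leq pL$. Each monomial of $G$ can thus be written as $x^{\alpha+p\beta}$ with $\alpha\in\{0,\ldots,p-1\}^n$ and $|\beta|\leq L$. In our ring $(b_i(1+u_i))^p=b_i$. Hence every column is an $\F_p$-linear combination of the vectors
\[
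(b,\kappa)\mapsto g(b)\cdot\Big(\text{coefficient of }u^\kappa\text{ in }\big(b(1+u)\big)^\alpha\Big),
\]
where $g$ is a monomial of degree at most $2L$. There are $p^n$ choices of $\alpha$. The functions $b\mapsto g(b)$ span a space of dimension at most $h_S(2L)$ over $\F_p$, since reduction modulo $p$ cannot increase the rank of an integer matrix. We conclude by lemma \ref{lemma_doubling}.
\end{proof}

\subsection{The determinant argument}

\begin{theorem}\label{thm_core}
Let $v\geq n\geq2$ and $Q\geq10n\log(2v)$ be integers, and let $X\geq Q^{17n^2}$. For any choice of the integers $c_p$, there are at most $Q^{17n^2}$ points $b\in\Pi(n,v)$ such that
\begin{equation}\label{eq_many}
\theta(\mathcal P_b;X)\geq\frac{10n\log(2v)}{Q}\,X.
\end{equation}
\end{theorem}

\begin{proof}
Put $\delta=10n\log(2v)/Q\leq1$. As $\log(2v)>1$, we have
\begin{equation}\label{eq_small}
Q\geq\delta Q\geq20,\qquad n\leq\delta Q/10,\qquad\log(2v)\leq\delta Q/20.
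\end{equation}
We choose
\[
L=Q^{6n},\qquad B=(16L)^{n+1},\qquad D=\lceil X/Q^4\rceil,\qquad T=(2n+1)nD.
\]
Using $16\leq Q$ and $n\geq2$, we find
\[
(2n+1)4^n(2L)^{n+1}\leq B\leq Q^{(6n+1)(n+1)}\leq D,\qquad B(L+1)^n\leq Q^{(6n+1)(2n+1)}\leq Q^{17n^2}.
\]
Suppose that more than $Q^{17n^2}$ points satisfy \eqref{eq_many}. Let $S$ be a subset of them given by lemma \ref{lemma_robust}, and form the matrix $\Phi$. It has
\[
R=\binom{D+n}{n}\,h_S(L)\,L
\]
columns.

We claim that these columns are linearly independent over $\Q$. A relation among them gives a polynomial $F=\sum_{m,l}g_{m,l}(y)x^mz^l$ of type $(D,2L)$, with each $g_{m,l}$ in the span of $\mathcal M$, such that $F(b(1+u),b,\lambda_b(u))$ vanishes to order greater than $T$ for every $b\in S$. Substitute $1+u=e^t$ and apply proposition \ref{prop_zero} with $M=2L$. It shows that $F(x,b,z)=0$ for all but at most $B$ points $b\in S$. By the choice of $S$, every $g_{m,l}$ then vanishes on $S$, and by the choice of $\mathcal M$ it is zero. This proves the claim.

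Pick $R$ rows whose determinant $\Delta$ is nonzero, and let $R_b$ be the number of them that belong to the point $b$. With $d$ as in lemma \ref{lemma_size}, the number $d^R\Delta$ is a nonzero integer. We have $R\leq(D+1)^{2n+1}$, so $\log R\leq T$. Expanding the determinant and using lemma \ref{lemma_size} gives
\begin{equation}\label{eq_upper}
\frac1R\log|d^R\Delta|\leq T(4+2\log L)+2D\log(2v).
\end{equation}

Now let $T<p\leq X$. Since $\binom{D+n}{n}\geq(D/n)^n$, the bound of lemma \ref{lemma_rank} is at most
\[
(2X)^nh_S(L)\leq\frac{(2nX/D)^n}{L}R\leq\frac{Q^{5n}}{Q^{6n}}R\leq\frac{\delta R}{20}.
\]
The entries of $\Phi$ are $p$-integral, so the $p$-adic valuation of $\Delta$ is at least the corank of our square matrix modulo $p$. Hence
\[
\operatorname{ord}_p(\Delta)\geq\sum_{b\in S:\ p\in\mathcal P_b}R_b-\frac{\delta R}{20}.
\]
Multiply by $\log p$ and sum over $T<p\leq X$. From \eqref{eq_many} and $\sum_bR_b=R$ we get
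\begin{equation}\label{eq_lower}
\frac1R\log|d^R\Delta|\geq\delta X-\theta(T)-\frac{\delta}{20}\theta(X)\geq\frac9{10}\delta X-2T.
\end{equation}
Finally we compare \eqref{eq_upper} and \eqref{eq_lower}. Using $T\leq3n^2D$ and $\log L\leq6nQ$, then \eqref{eq_small}, and then $D\leq2X/Q^4$, we obtain
\[
\frac9{10}\delta X\leq D\big(18n^2+36n^3Q+2\log(2v)\big)\leq D\cdot\frac{\delta Q^4}{20}\leq\frac{\delta X}{10},
\]
a contradiction.
\end{proof}

\begin{corollary}\label{cor_sets}
Let $\mathcal A$ be a set of integers in $[1,N]$. Let $n\geq2$ and $Q\geq1$ be integers with
\[
(\#\mathcal A)^n>nN\,Q^{17n^2}.
\]
Let $\mathcal P$ be the set of primes $p$ that divide no element of $\mathcal A$ and for which $q_p$ is constant on $\mathcal A$. Then for all $X\geq Q^{17n^2}$ we have
\[
\theta(\mathcal P;X)\leq\frac{20n\log(2nN)}{Q}\,X.
\]
\end{corollary}

\begin{proof}
We may assume $Q\geq10n\log(2nN)$, since otherwise the bound exceeds $2X$. For some $v\leq nN$, more than $Q^{17n^2}$ points of $\mathcal A^n$ lie in $\Pi(n,v)$. For $p\in\mathcal P$, choose $c_p$ congruent to $v$ times the common value of $q_p$ on $\mathcal A$. By \eqref{eq_entropy}, each of these points $b$ has $\mathcal P\subseteq\mathcal P_b$. By theorem \ref{thm_core}, at least one of them fails \eqref{eq_many}.
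\end{proof}

\section{Conclusion}\label{sect_conclusion}

It remains to choose $\mathcal A$ and $n$ in each application.

\begin{proof}[Proof of theorem \ref{thm_main}]
The statement is trivial for $s\leq3$, so let $s\geq4$. Let $e$ be the product of the denominators of the $a_i$, and take
\[
\mathcal A=\Big\{e\prod_{i\in I}a_i\ \Big|\ I\subseteq\{1,\ldots,s\}\Big\}.
\]
This is a set of $2^s$ positive integers, all at most $N=H^s$. A prime $p\in\mathcal W$ divides none of them, and $q_p$ takes the constant value $q_p(e)$ on $\mathcal A$. Put
\[
n=\lceil4\log_2H\rceil\leq5\log_2H,\qquad Q=\lfloor2^{s/(34n)}\rfloor.
\]
Then $N\leq2^{sn/4}$, $n<2^{sn/4}$ and $Q^{17n^2}\leq2^{sn/2}\leq H^{3s}$. So corollary \ref{cor_sets} applies to every $X\geq H^{3s}$. As $170/(\log2)^2<354$, we have $Q\geq\frac12\exp(s/(354\log H))$. Therefore
\[
\frac{\theta(\mathcal W;X)}{X}\ll s(\log H)^2\exp\left(-\frac{s}{354\log H}\right)\ll(\log H)^3\exp\left(-\frac{s}{400\log H}\right).\qedhere
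\]
\end{proof}

\begin{proof}[Proof of corollary \ref{cor_rank}]
If $a_1,\ldots,a_s$ are exceptional and multiplicatively independent, then $\mathcal W$ has density $1$. Letting $X\to\infty$ in theorem \ref{thm_main} gives $\exp(s/(400\log H))\ll(\log H)^3$, so $s\ll\log H\log\log H$. The second assertion follows because distinct primes are multiplicatively independent.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm_count}]
Let $\mathcal A$ be the set to be counted and put $\tau=\log(1/\delta)$. We may assume that $H$ is large and that $\tau\leq\log H$, as otherwise the bound $\#\mathcal A\leq H$ suffices. Fix $n\geq2$ and set
\[
\eta=\delta^n/8,\qquad Q=\lceil20n\log(2nH)/\eta\rceil.
\]
Give each prime $p\leq X$ the probability $\log p/\theta(X)$. Take $X\geq Q^{17n^2}$ so large that $\theta(X)\geq X/2$ and that, for every $a\in\mathcal A$, the set $\mathcal W_a$ of Wieferich primes to the base $a$ has probability at least $(1-1/n)\delta$.

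Let $\rho(p)$ be the proportion of $a\in\mathcal A$ with $p\in\mathcal W_a$. The average over $b\in\mathcal A^n$ of the probability of $\mathcal W_{b_1}\cap\cdots\cap\mathcal W_{b_n}$ is the expectation of $\rho^n$. By Jensen's inequality this is at least $(1-1/n)^n\delta^n\geq2\eta$. So the intersection has probability at least $\eta$ for at least $\eta(\#\mathcal A)^n$ points $b$. By \eqref{eq_entropy}, each of them satisfies \eqref{eq_many} with all $c_p=0$ and $v=\sum_ib_i\leq nH$. Summing the bound of theorem \ref{thm_core} over $v$ gives $\eta(\#\mathcal A)^n\leq nHQ^{17n^2}$, whence
\[
\log\#\mathcal A\ll\frac{\log H}{n}+n\log n+n\log\log H+n^2\tau.
\]
The theorem follows on taking
\[
n=1+\left\lfloor\min\left\{\Big(\frac{\log H}{\log\log H}\Big)^{1/2},\Big(\frac{\log H}{\tau}\Big)^{1/3}\right\}\right\rfloor,
\]
where the second term in the minimum is omitted if $\tau=0$.
\end{proof}

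\begin{proof}[Proof of theorem \ref{thm_least}]
Let $\mathcal L_Y=\{p\mid\ell_p>Y\}$. These primes are Wieferich to every prime base up to $Y$.

For part 1 we may assume that $Y$ is large. Apply theorem \ref{thm_main}, with $H=Y$, to $s=\lfloor Y/(3\log Y)\rfloor$ distinct primes up to $Y$. Since $H^{3s}\leq e^Y\leq X$, we get $\theta(\mathcal L_Y;X)\ll X\exp(-cY/(\log Y)^2)$ for some absolute $c\in(0,1/4]$. Now
\[
\#\{p\leq X\mid p\in\mathcal L_Y\}\leq\sqrt X+\frac{2\,\theta(\mathcal L_Y;X)}{\log X},
\]
and the term $\sqrt X$ is absorbed because $\exp(-cY/(\log Y)^2)\geq X^{-1/4}$.

For part 2, summing part 1 over integers $Y$ shows that the primes with $\ell_p\leq\log X$ contribute $O_k(\pi(X))$. For the other primes we use Lenstra's bound $\ell_p\ll(\log p)^2$ \cite{Lenstra} and part 1 with $Y=\log X$. Their contribution is
\[
\ll_k(\log X)^{2k}\,\pi(X)\exp\left(-\frac{c\log X}{(\log\log X)^2}\right)\ll_k\pi(X).
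\]

For part 3, let $X$ be large in terms of $\varepsilon$. Put $Y=(\log X)^{1+\varepsilon/2}$ and $j=\lfloor\log X/\log Y\rfloor$, and let $\mathcal A\subset[1,X]$ be the set of products of $j$ distinct primes up to $Y$. Then
\[
\#\mathcal A\geq(\pi(Y)/j)^j=X^{\varepsilon/(2+\varepsilon)+o(1)}.
\]
Fix an integer $n\geq3(2+\varepsilon)/\varepsilon$ and set $Q=\lfloor X^{1/(17n^2)}\rfloor$. Corollary \ref{cor_sets} applies with $N=X$, and gives
\[
\theta(\mathcal L_Y;X)\ll_\varepsilon X^{1-1/(17n^2)}\log X.
\]
Every prime $p>\sqrt X$ with $\ell_p>(\log p)^{1+\varepsilon}$ belongs to $\mathcal L_Y$. We can therefore take $\gamma=1/(18n^2)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ax} J.~Ax, On Schanuel's conjectures, \emph{Ann. of Math.} 93 (1971), 252--268.

\bibitem{Bachmann} H.~Bachmann, There are infinitely many non-Wolstenholme and non-Wieferich primes, preprint (2026), arXiv:2612.09531.

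\bibitem{BFKS} J.~Bourgain, K.~Ford, S.~V.~Konyagin and I.~E.~Shparlinski, On the divisibility of Fermat quotients, \emph{Michigan Math. J.} 59 (2010), 313--328.

\bibitem{Faltings} G.~Faltings, Diophantine approximation on abelian varieties, \emph{Ann. of Math.} 133 (1991), 549--576.

\bibitem{HeathBrown} D.~R.~Heath-Brown, An estimate for Heilbronn's exponential sum, in \emph{Analytic Number Theory, Vol.~2}, Progr. Math. 139, Birkh\"auser, 1996, 451--463.

\bibitem{Kontsevich} M.~Kontsevich, The $1\frac12$-logarithm, appendix to P.~Elbaz-Vincent and H.~Gangl, On poly(ana)logs I, \emph{Compositio Math.} 130 (2002).

\bibitem{Laurent} M.~Laurent, Sur quelques r\'esultats r\'ecents de transcendance, \emph{Ast\'erisque} 198--200 (1991), 209--230.

\bibitem{Leinster} T.~Leinster, Entropy modulo a prime, arXiv:1903.06961.

\bibitem{Lenstra} H.~W.~Lenstra, Jr., Miller's primality test, \emph{Inform. Process. Lett.} 8 (1979), 86--88.

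\bibitem{Matsusaka} T.~Matsusaka, One of the numbers $Z_{\mathcal A}(3)$ and $Z_{\mathcal A}(5)$ is non-zero, preprint (2026), arXiv:2611.36287.

\bibitem{OneThird} \emph{More than one third of primes are non-Wieferich}, preprint (2026), arXiv:2612.36233.

\bibitem{Nishibuchi} Nishibuchi, Infinitude of non-Wall-Sun-Sun primes, preprint (2026), arXiv:2612.24870.

\bibitem{Philippon} P.~Philippon, Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs, \emph{Bull. Soc. Math. France} 114 (1986), 355--383.

\bibitem{Shteinikov} Yu.~N.~Shteinikov, Divisibility of Fermat quotients, \emph{Math. Notes} 92 (2012), 108--114.

\bibitem{Silverman} J.~H.~Silverman, Wieferich's criterion and the $abc$-conjecture, \emph{J. Number Theory} 30 (1988), 226--237.

\bibitem{Wustholz} G.~W\"ustholz, Multiplicity estimates on group varieties, \emph{Ann. of Math.} 129 (1989), 471--500.

\end{thebibliography}

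\end{document}
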